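# The master field of the matrix Φ⁴ theory in dimensions two and three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct the 't Hooft limit of the renormalised Hermitian matrix Φ⁴ theory on ℝ² and ℝ³. At every coupling we bound the field in operator norm, uniformly in the matrix size, the lattice spacing and the volume. At weak coupling the field converges strongly, however these three limits are taken, to a Euclidean covariant, non-semicircular field of bounded operators. Its moments are the sums of the planar perturbation series. The main tool is a finite-N version of the moment argument with which Deya and Schott constructed a Lévy area for non-commutative fractional Brownian motion.

## 1. Introduction

### The model

Let $d\in\{2,3\}$, $N,L,n\ge1$, $\varepsilon=2^{-n}$ and $\nu=(N,\varepsilon,L)$. Functions on $\mathbb T=\varepsilon\mathbb Z^d/L\mathbb Z^d$ are extended periodically, and $\int dx=\varepsilon^d\sum_x$. Write $\operatorname{tr}=N^{-1}\operatorname{Tr}$. Let $\|\cdot\|$ be the operator norm and $\|F\|_p=(\mathbb E\|F\|^p)^{1/p}$.

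Let $\mathcal C_0$ be the Green function of $1-\Delta$ on $\mathbb T$, and put
$$c_1=\mathcal C_0(0),\qquad c_2=\tfrac13\int_{\mathbb T}\mathcal C_0^3,\qquad \mathfrak Ba=3(1+3N^{-2})a+6\operatorname{tr}a .$$
The matrix $\Phi^4_d$ model is the random field $\Phi$ of Hermitian $N\times N$ matrices with density proportional to
$$\exp\Big(-N\int_{\mathbb T}\operatorname{Tr}\Big[\tfrac12\Phi(1-\Delta)\Phi+\tfrac\lambda4\Phi^4-\tfrac{\lambda c_1}2\Phi(2\Phi+\operatorname{tr}\Phi)+\tfrac{\lambda^2c_2}2\Phi\,\mathfrak B\Phi\Big]dx\Big).\tag{1}$$
The last two terms are the Wick and sunset counterterms. We write $\Phi(\varphi)=\int\varphi\,\Phi\,dx$.

't Hooft [1] predicted that as $N\to\infty$ such a theory is given by its planar diagrams. The limit should be described by one non-random, operator-valued *master field* [2]. The problem is to prove this for the continuum theory.

### Previous results

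- For finitely many matrices with weak or convex interaction, the planar limit is established in [3] and convergence of operator norms in [4]. See also [5]. These results do not cover divergent counterterms, which make the action (1) non-convex as $\varepsilon\to0$.
- Planar diagrams of continuum theories were summed in [6], without identifying the sum as a limit of finite-$N$ measures.
- Continuum large-$N$ limits are known for the *vector* model, whose limit is Gaussian. See [7] for $d=2$, [8] for $d=3$, and [9] for $\mathbb R^2$ at all couplings.
- Master fields are known for the exactly solvable two-dimensional Yang–Mills theory [10], and for lattice gauge theories at fixed spacing and strong coupling [11].
- The closest work is that of Chandra, Hairer and Peev [12]. They solve the $\Phi^4_3$ Langevin equation with $q$-Gaussian noise, which includes the free case $N=\infty$. Their solution lives on a torus and is local in time. They use a norm stronger than the operator norm, in order to control renormalised products $:\!XvX\!:$.

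To my knowledge, neither bounds uniform in $N$ nor the large-$N$ limit were known for the continuum matrix model, even on the two-dimensional torus.

### New results

All constants, including those in $\lesssim$, are independent of $\nu$, $\lambda$ and $p$. Call a random variable $K$ *tame* if $\|K\|_p\le C(1+p/N)^C$ for all $p\ge1$. Taking $p=N$ shows that a tame variable is bounded by a constant outside an event of probability $e^{-N}$.

**Theorem A (all couplings).** For every $\lambda>0$ and $\nu$ there are a translation-invariant coupling of $\Phi$ with the Gaussian field $\Phi^0$ (the case $\lambda=0$) and a tame $K$ such that
$$\|\Phi(x)-\Phi^0(x)\|\le(1+\lambda^{3/2})\,K\,(1+|x|)^{1/25}\quad\text{for all }x .$$
In particular,
$$\|\Phi(\varphi)\|_p\le C(1+\lambda^{3/2})(1+p/N)^C\big(\|\varphi\|_{L^1(\mathbb T)}+\|\varphi\|_{L^2(\mathbb T)}\big).$$

Let $(\mathcal S,\tau)$ be the tracial $C^*$-algebra generated by a free semicircular white noise $s(h)$, $h\in L^2(\mathbb R^{1+d})$. Euclidean motions of $\mathbb R^d$ act on it by automorphisms.

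**Theorem B (the master field).** There are $\lambda_0>0$ and Euclidean covariant $\mathcal S$-valued tempered distributions $\boldsymbol\Phi_\lambda$ on $\mathbb R^d$, holomorphic in $|\lambda|<\lambda_0$, with the following properties.

1. Let $0<\lambda<\lambda_0$, and let $N\to\infty$, $\varepsilon\to0$, $L\to\infty$ at arbitrary relative rates. For all real $\varphi_i\in C_c^\infty(\mathbb R^d)$ and every non-commutative polynomial $\mathsf P$, in every $L^p$ with $p<\infty$,
$$\operatorname{tr}\mathsf P(\Phi(\varphi_1),\dots,\Phi(\varphi_l))\to\tau\big(\mathsf P(\boldsymbol\Phi_\lambda(\varphi_1),\dots,\boldsymbol\Phi_\lambda(\varphi_l))\big),$$
$$\|\mathsf P(\Phi(\varphi_1),\dots,\Phi(\varphi_l))\|\to\|\mathsf P(\boldsymbol\Phi_\lambda(\varphi_1),\dots,\boldsymbol\Phi_\lambda(\varphi_l))\| .$$
2. The Taylor series of $\tau(\boldsymbol\Phi_\lambda(\varphi_1)\cdots\boldsymbol\Phi_\lambda(\varphi_l))$ is the renormalised planar perturbation series.
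3. The fourth free cumulant of $\boldsymbol\Phi_\lambda(\varphi)$ is $-\lambda\int((1-\Delta)^{-1}\varphi)^4+O(\lambda^2)$. So the field is not semicircular for small $\lambda>0$.

By Theorem A, at fixed $N$ the laws of $\Phi$ are tight as tempered distributions when $\varepsilon\to0$ and $L\to\infty$. Its moment bounds and a diagonal argument show that part 1 also holds for any choice of these continuum, infinite-volume limit points. I do not prove uniqueness of the large-$N$ limit at large coupling.

### Method

Deya and Schott [13] bound the operator norm of a Lévy area $\int\delta X\,U\,dX$, where $U$ belongs to the past. They expand a high moment by Wick's formula, remove the self-pairings, bound each remaining pairing by Cauchy–Schwarz, and count the pairings. Their constant grows exponentially with the degree of $U$.

We run this argument at finite $N$ and conditionally on the past. An insertion then costs only its operator norm. We split the solution of the Langevin equation according to time delay, so that every dangerous insertion lies in the past. The whole analysis therefore takes place in operator norm, where a maximum principle is available.

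From the scalar theory we borrow the expansion of the solution [14, 15], the decomposition of the heat kernel in time [16], and the use of a maximum principle [17].

## 2. Wick polynomials with insertions

Let $\xi$ be Hermitian white noise on $\mathbb R\times\mathbb T$:
$$\mathbb E\,\xi(h)_{ab}\xi(h')_{cd}=N^{-1}(h,h')\,\delta_{ad}\delta_{bc}.$$
We call $(h,h')$ the covariance of $\xi(h)$ and $\xi(h')$. Let $(\mathcal F_t)$ be a filtration to which $\xi$ is adapted, such that the noise after time $t$ is independent of $\mathcal F_t$. A GUE matrix $Z$ of variance one satisfies $\|Z\|_p\lesssim(1+p/N)^{1/2}$ and
$$\mathbb E\,ZaZ=\operatorname{tr}a,\qquad \mathbb E\,Z\operatorname{tr}(aZ)=N^{-2}a.\tag2$$

A *monomial* of degree $q$ is an expression $\mathsf M(x_1,\dots,x_q)=m_0\operatorname{tr}(m_1)\cdots\operatorname{tr}(m_l)$. Here the $m_i$ are products of variables and of matrices called *insertions*, and each variable occurs exactly once in $\mathsf M$. Let $|\mathsf M|$ be the product of the norms of the insertions. For jointly Gaussian $Z_1,\dots,Z_q$, called *legs*, $:\!\mathsf M(Z_1,\dots,Z_q)\!:$ is the entrywise Wick product. Insertions are treated as constants in this definition, even when they are random.

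Let $d\theta$ be a finite positive measure. Let the $\mathsf M_\theta$ be monomials that differ only in their insertions, with $|\mathsf M_\theta|\le1$. Let the $h_{\alpha,\theta}\ge0$ be deterministic and bounded in $L^2$. Put
$$F=\int :\!\mathsf M_\theta\big(\xi(h_{1,\theta}),\dots,\xi(h_{q,\theta})\big)\!:\,d\theta .$$

**Lemma 1.** If the insertions are deterministic, then
$$\|F\|_p^2\le C_q(1+p/N)^q\iint\prod_\alpha(h_{\alpha,\theta},h_{\alpha,\theta'})\,d\theta\,d\theta'.$$

The free analogue without insertions is the Haagerup–Bożejko inequality; see [18].

*Proof.* The double integral is $\|T\|_{L^2}^2$, where $T=\int h_{1,\theta}\otimes\dots\otimes h_{q,\theta}\,d\theta$. Expand $\mathbb E\operatorname{tr}(FF^*)^k$ by Wick's formula. Because of the Wick ordering, only pairings with no pair inside a single copy of $F$ or $F^*$ occur.

Fix a pairing and $\theta_1,\dots,\theta_{2k}$. The sum over matrix indices gives a power of $N$ times one factor $\operatorname{Tr}(\text{product of insertions})$ for each index loop. Its modulus is at most the value obtained when all insertions are the identity.

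The product of covariances is nonnegative. Its integral over the $\theta_i$ is a complete contraction of $2k$ copies of $T$, in which no copy is contracted with itself. By Cauchy–Schwarz, contracting two tensors over all their shared variables gives a tensor whose $L^2$ norm is at most the product of their norms. So the integral is at most $\|T\|_{L^2}^{2k}$.

Now sum the identity-insertion values over *all* pairings. The result is $\mathbb E\operatorname{tr}(M_0M_0^*)^k$, where $M_0$ is the monomial with identity insertions evaluated at $(Z,\dots,Z)$. Since $\|M_0\|\le\|Z\|^q$,
$$\mathbb E\|F\|^{2k}\le N\,\mathbb E\operatorname{tr}(FF^*)^k\le N\,\|T\|_{L^2}^{2k}\,\mathbb E\|Z\|^{2kq}.$$
Take $k=\lceil p\rceil+N$. ∎

**Lemma 2.** Suppose that the insertions are $\mathcal F_s$-measurable and that $\|h_{\alpha,\theta}1_{t\le s}\|_{L^2}^2\le\pi_\alpha$. Then
$$\|F\|_p^2\le C_q(1+p/N)^q\iint\prod_\alpha\big((h_{\alpha,\theta},h_{\alpha,\theta'})+\pi_\alpha\big)\,d\theta\,d\theta'.$$

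*Proof.* We may take $p\ge2$. Split each $h$ into its parts $h^-$ and $h^+$ before and after time $s$. Consider the term in which exactly the legs $\alpha\in J$ lie in the past. By independence, its Wick product factorises entrywise into a past and a future Wick product.

Write the past factor as an alternating sum over partial pairings. By (2), each contraction turns a monomial into a monomial with the same insertions, multiplied by a covariance and by $1$ or $N^{-2}$. Regard the uncontracted past legs as further insertions.

We obtain boundedly many monomials in the future legs. Their norms are bounded by $\mathcal F_s$-measurable variables $D_\theta$, and Hölder's inequality gives $\|D_\theta\|_p^2\lesssim\prod_{\alpha\in J}(1+p/N)\pi_\alpha$. Apply Lemma 1 conditionally on $\mathcal F_s$, with the measure $D_\theta\,d\theta$. The squared $L^p$ norm of our term is then at most a constant times
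$$(1+p/N)^{q-|J|}\,\Big\|\iint D_\theta D_{\theta'}\prod_{\alpha\notin J}(h^+_{\alpha,\theta},h^+_{\alpha,\theta'})\,d\theta\, d\theta'\Big\|_{p/2}.$$
Conclude by Minkowski's inequality and $0\le h^+\le h$. ∎

## 3. The Langevin equation and its scales

### Kernels

For $z=(t,x)\in\mathbb R\times\varepsilon\mathbb Z^d$ let $|z|=|t|^{1/2}+|x|$ and $\rho(z)=1+|z|$. Convolutions are taken over this set. Let $G(t,x)\ge0$ be the kernel of $P_t=e^{t(\Delta-1)}$, with $G=0$ for $t<0$. With $R_t=\sqrt t+\varepsilon$, the standard lattice heat kernel bounds are, for every $D$,
$$G(t,x)\lesssim_D e^{-t}R_t^{-d}(1+|x|/R_t)^{-D},\qquad R_t\|\nabla G(t)\|_{L^1}+R_t^2\|\partial_tG(t)\|_{L^1}\lesssim e^{-t/2}.$$

Put $r_k=2^{-k}$. Let $t_k=4^{-k}$ for $0\le k<n$, and let $t_n=0$ and $t_{-1}=\infty$. Set
$$G^k=G\,1_{t_k\le t<t_{k-1}},\qquad\text{so that}\quad G=\sum_{k=0}^nG^k.$$
We write $\Gamma_k$ for any nonnegative kernel supported in $t\ge0$ with $\Gamma_k\lesssim_D r_k^{-d-2}(1+|z|/r_k)^{-D}$ for all $D$. Then $G^k\le r_k^2\Gamma_k$. An *$r_k$-average* is an integral against such a kernel. A *spatial $r_k$-average* is defined in the same way on $\varepsilon\mathbb Z^d$, with the factor $r_k^{-d}$.

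Let $\Psi_k$ be the set of kernels $\zeta(t)G^k(t,x)$ with $\zeta$ monotone and $0\le\zeta\le1$. The derivative bounds, and the bounded variation of the time cutoff, give
$$\int|\psi(y+z)-\psi(y)|\,dy\lesssim r_k|z|\qquad(\psi\in\Psi_k).\tag3$$
For matrix-valued functions define
$$[F]_k(z)=r_k^{-2}\sup_{\psi\in\Psi_k}\|\psi*F(z)\|,\qquad |a|(z)=\sup_{z':\,t'\le t}\rho(z-z')^{-2}\|a(z')\| .$$

A *weight* is a positive function with $\omega(z')\le\rho(z-z')\omega(z)$. If $\|F\|\le\omega$, where $\omega$ is a fixed product of powers of weights, then $[F]_k\lesssim\omega$. We use this without further comment.

### The equation

Let $\sigma=\sqrt\lambda$ and
$$Y_k=\sigma\sqrt2\,G^k*\xi,\qquad X_k=\sum_{l\le k}Y_l,\qquad X=X_n .$$
The covariance of $X$ is $\sigma^2\mathcal C$, where $\mathcal C(t,x)=\int_{|t|}^\infty G^{\rm per}(s,x)\,ds$ and "per" denotes periodisation in space.

Let $\langle a,b,c\rangle$ be the average of the six ordered products of $a,b,c$. Put
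$$A_k[a]=3:\!\langle X_k,X_k,a\rangle\!:,\quad A=A_n,\qquad W=\,:\!X^3\!:,\quad w_k=G^k*W,$$
$$\beta_k=\sigma^4G^k\mathcal C^2,\qquad B_k=\Big(\int\beta_k\Big)\mathfrak B,\qquad B=\sum_kB_k .$$
Since $\partial_t\mathcal C=-G^{\rm per}$ for $t>0$, we have $B=\sigma^4c_2\mathfrak B$.

The measure (1) is invariant for a finite-dimensional Langevin diffusion driven by $\sqrt2\,\xi$. Let $\Phi(t,x)$ be its stationary version, and include its past in $\mathcal F_t$. Write $\sigma\Phi=X+v$. By (2), the equation becomes
$$v=-G*\big(W+A[v]+3\langle X,v,v\rangle+v^3+B(X+v)\big).\tag4$$

A *field* will mean a matrix-valued process on $\mathbb R\times\mathbb T$ that is continuous in time and jointly stationary with $(\Phi,\xi)$, and whose supremum over a unit cell has all moments for each fixed $\nu$. Almost surely, a field grows more slowly than every positive power of $\rho$. A field $a$ has *delay* $s$ if $a(t,x)$ is $\mathcal F_{t-s}$-measurable. If $f$ is adapted, then $G^k*f$ has delay $t_k$.

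### Covariances

**Lemma 3.** Let $\sigma=1$ and $r,\ell\in\{r_0,\dots,r_n\}$.

(a) Covariances among the $X_k$ at points $z,z'$ lie in $[0,\mathcal C(z-z')]$. Those involving $X_k$ are $\lesssim r_k^{-1}$. If $t-t'\ge t_k$, the covariance of $X_k(z)$ and $X(z')$ equals $\mathcal C(z-z')$.

(b) For any translate of $\mathcal C$, spatial $\ell$-averages of $\mathcal C^q$ are $\lesssim\ell^{-q}$ for $q\le2$, and $r$-averages of $\mathcal C^q$ are $\lesssim r^{-q}$ for $q\le4$.

(c) For $k\ge1$, spatial $\ell$-averages of the equal-time covariance of $Y_k$ are $\lesssim r_k^2\ell^{-3}$.

(d) The variance of $X_k(z)-X_k(z')$ is $\lesssim|z-z'|\,r_k^{-2}$.

*Proof.* (a) The covariance of $X_k(z)$ and $X(z')$ is $\int_{s_0}^\infty G^{\rm per}(s,x-x')\,ds$, where $s_0=t+t'-2\min(t-t_k,t')\ge\max(t_k,|t-t'|)$. This is $\lesssim\sum_{l\le k}r_l^{2-d}\lesssim r_k^{-1}$. The other covariances are smaller, by positivity.

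(b) We have $\mathcal C\lesssim\sum_lr_l^{2-d}\big((1+|z|/r_l)^{-D}\big)^{\rm per}$. By Minkowski's inequality, the two $L^q$ norms are bounded by
$$\sum_lr_l^{2-d}\min(1,r_l/\ell)^{d/q}\lesssim\ell^{-1}\qquad\text{and}\qquad\sum_lr_l^{2-d}\min(1,r_l/r)^{(d+2)/q}\lesssim r^{-1}.$$

(c) This covariance has integral $\lesssim r_k^2$ over $\mathbb T$, and the periodised averaging kernel is $\lesssim\ell^{-d}\le\ell^{-3}$.

(d) By (3), the periodised kernel of $Y_l(z)-Y_l(z')$ has $L^1$ norm $\lesssim r_l|z-z'|$. Its supremum is $\lesssim r_l^{-3}$. Sum the resulting $L^2$ norms over $l\le k$. ∎

In particular $|\beta_k|\le|\sigma|^4\Gamma_k$. Of $B_0$ we shall use only that $\sigma^{-4}B_0$ is bounded and convergent. So in $d=2$, where $c_2$ converges, the proofs also apply with the sunset counterterm omitted.

## 4. Stochastic estimates

In this section and the next, $\sigma$ may be complex. Fix
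$$\kappa=\tfrac1{100},\qquad\gamma=\tfrac{17}{16},\qquad j(k)=\lfloor k/2\rfloor-1 .$$
Then $r_{j(k)}\asymp r_k^{1/2}$. The second-order objects are
$$S^0_k=A_k[w_k]-B_kX,\qquad S^1_k[b]=A_k\big[G^k*A[b]\big]-\beta_k*\mathfrak Bb,\qquad S^2_k[b]=\langle X_k,w_k,b\rangle .$$

**Lemma 4.** For each pair $0\le i<k\le n$, let $a,a'$ be fields with delay $t_{k-1}$, and let $b$ be a field with delay $t_{j(k)}$, with $b=0$ if $k=1$. These fields may depend on $(i,k)$. There is a tame $K\ge1$ such that, with $\mathsf K=|\sigma|K\rho^\kappa$, the following bounds hold almost surely at every point. First,
$$\|X_k\|\le\mathsf Kr_k^{-1/2-\kappa},\qquad\|w_k\|\le\mathsf K^3r_k^{1/2-\kappa}\qquad(0\le k\le n).\tag5$$
Second, for $i<k$, with $r=r_k$, $\ell=r_i$ and $\vartheta=r^{-\kappa}(r/\ell)^{1/4}$,
$$\begin{aligned}
[\langle Y_k,a,a'\rangle]_i&\le\mathsf K\vartheta\,\ell^{-1/2}|a||a'|, &\qquad [(A_k-A_{k-1})[a]]_i&\le\mathsf K^2\vartheta\,\ell^{-1}|a|,\\
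[S^0_k]_i&\le\mathsf K^5\vartheta\,\ell^{-1/2}, & [S^1_k[b]]_i+[S^2_k[b]]_i&\le\mathsf K^4\vartheta\,|b| .
\end{aligned}\tag6$$
The variable $K$ depends on the inserted fields, but the constants in its moment bounds do not.

*Proof.* By homogeneity take $\sigma=1$. Let $p_0=1000$. It suffices to consider $p\ge p_0$.

**Step 1: proof of (5).** By Lemmas 1 and 3(b) and by (3),
$$\|w_k(z)\|_p^2\lesssim(1+p/N)^3r_k,\qquad\|w_k(z)-w_k(z')\|_p^2\lesssim(1+p/N)^3|z-z'| .$$
Here we used $\iint|\psi(y)||\psi(y')|\,\mathcal C(y-y')^3\le\|\psi\|_{L^1}\sup(|\psi|*\mathcal C^3)$. Lemma 3(a,d) gives the corresponding bounds for $X_k$.

By Kolmogorov's criterion, the supremum of $r_k^{1/2}\|X_k\|+r_k^{-1/2}\|w_k\|$ over a parabolic cell of size $r_k$ is tame. Multiply these suprema by $r_k^\kappa\rho^{-\kappa}$ and take the $\ell^{p_0}$ norm over all cells and all $k$. The result is tame by Minkowski's inequality, since $\kappa p_0=10>d+2$.

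**Step 2: reduction of (6) to one point.** Let $Q=P_{t_{i+1}}$, which is a spatial $\ell$-average. The semigroup property gives $[F]_i\le\Gamma_i*\|QF\|$.

For each field $F$ in (6), let $H(z)$ be $\|QF(z)\|$ divided by the asserted bound at $z$, with the powers of $\mathsf K$ and the factor $r^{-\kappa}$ omitted. We claim that
$$\|H(z)\|_p\lesssim(1+p/N)^{5/2}.\tag7$$

Assume (7). Then $K_{ik}=\|\rho^{-\kappa}H\|_{L^{p_0}(dz)}$ is tame, by Minkowski's inequality. Hölder's inequality gives $\Gamma_i*H\lesssim\ell^{-\kappa/2}\rho^\kappa K_{ik}$. Also $|a|(z')\le\rho(z-z')^2|a|(z)$ for $t'\le t$, and the power of $\rho$ is absorbed by $\Gamma_i$. So (6) holds once $K\ge C\sum_{i<k}r_k^{\kappa/2}K_{ik}$, and this sum is tame.

To prove (7), fix $z=(t,x)$ and divide the insertions by $|a|(z)$, $|a'|(z)$ or $|b|(z)$. These normalising variables have the same delay as the insertions. The normalised insertions are bounded by $\rho(z-\cdot)^2$, which the averaging kernels absorb. It remains to bound the double integral in Lemma 2, which we call the *variance integral*.

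**Step 3: first-order terms.** Take $s=t-t_{k-1}$, so that $Y_k(t,\cdot)$ has no past part. By Lemma 3(c), the variance integral of $Q\langle Y_k,a,a'\rangle$ is $\lesssim r^2\ell^{-3}$. Next,
$$(A_k-A_{k-1})[a]=3:\!\langle Y_k,X_k+X_{k-1},a\rangle\!:.$$
The second leg contributes a factor $\lesssim r^{-1}$, so the variance integral is $\lesssim r\ell^{-3}$. Both bounds imply (7).

**Step 4: double contractions.** Each product in $S_k^0,S_k^1,S_k^2$ has outer legs $X_k(t,y)$ and inner legs $X((t,y)-z')$. The variable $y$ is integrated against the kernel of $Q$, and $z'$ against $G^k$. Expand the product of the two Wick polynomials over contractions between outer and inner legs. This is an algebraic identity for each value of the insertion.

Let $Z,Z'$ be independent GUE matrices of variance one, and let $\Sigma=6\langle Z,Z',b\rangle$ for a constant matrix $b$. By (2), each of $ZZ'\Sigma$, $Z\Sigma Z'$ and $\Sigma ZZ'$ has mean $(1+3N^{-2})b+2\operatorname{tr}b$. The three means add up to $\mathfrak Bb$.

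By Lemma 3(a), the double contractions in $A_k[G^k*A[b]]$ therefore equal $\beta_k*\mathfrak Bb$. They cancel in $S_k^1$. Those in $A_k[w_k]$ equal $\beta_k*\mathfrak BX$. Together with the counterterm, they contribute to $QS^0_k(z)$ the term
$$\int\beta_k(z')\,\mathfrak B\big(QX(z-z')-QX(z)\big)\,dz'.$$
Since $QX(t)=X_{i+1}(t+t_{i+1})$, Lemma 3(d) bounds its $L^p$ norm by $C(1+p/N)^{1/2}r^{1/2}\ell^{-1}$. This suffices.

**Step 5: the remaining terms.** Consider a term with $c\le1$ contractions, $q$ remaining outer legs and $q'$ remaining inner legs. Each contraction costs $Cr^{-1}$. So the variance integral is
$$\lesssim r^{4-2c}\operatorname{Av}\big[(\mathcal C_{\rm out}+\pi)^q(\mathcal C_{\rm in}+\pi)^{q'}\big].$$
Here $\operatorname{Av}$ averages over two copies of $(y,z')$, and $\mathcal C_{\rm out}$ and $\mathcal C_{\rm in}$ are the covariances between the two copies of an outer and of an inner leg.

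For $S^0_k$ we use Lemma 1, so $\pi=0$. For $S^1_k$ and $S^2_k$ we take $s=t-t_{j(k)}$. Since $j(k)\le k-2$, all legs are evaluated at times later than $s+t_{j(k)+1}$. Thus $\pi\lesssim r_{j(k)}^{-1}\lesssim r^{-1/2}$.

Lemma 3 gives three facts:

- $\mathcal C_{\rm out}\lesssim r^{-1}$.
- The $z'$-average of $\mathcal C_{\rm in}^{q'}$ is $\lesssim r^{-q'}$.
- For $q\le2$, the $y$-averages of $\mathcal C_{\rm out}^q$ and of $\mathcal C_{\rm in}^q$ are $\lesssim\ell^{-q}$.

They yield the following bounds.

| Object | $(c,q,q')$ | Variance integral |
|---|---|---|
| $S^1_k$ | $(0,2,2)$, $(1,1,1)$ | $r(\ell^{-1}+\pi)$ |
| $S^2_k$ | $(0,1,3)$ | $r(\ell^{-1}+\pi)$ |
| $S^2_k$ | $(1,0,2)$ | $r^2(\ell^{-1}+\pi)^2$ |
| $S^0_k$ | $(0,2,3)$, $(1,1,2)$ | $r\ell^{-2}$ |

Only the case $(1,1,2)$ needs comment. The function $f(y)=\operatorname{Av}_{z'}\mathcal C_{\rm in}^2$ satisfies $f\lesssim r^{-2}$ and $\operatorname{Av}_yf\lesssim\ell^{-2}$. By Cauchy–Schwarz, $\operatorname{Av}_y(\mathcal C_{\rm out}f)\lesssim r^{-1}\ell^{-2}$.

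Finally, $r(\ell^{-1}+\pi)\lesssim(r/\ell)^{1/2}$. This proves (7). ∎

Note that $\sum_{k>i}\vartheta\lesssim\ell^{-\kappa}$, and that (5) gives $\|A_k[a]\|\lesssim\mathsf K^2r_k^{-1-2\kappa}\|a\|$. Telescoping from scale $i$, we obtain, for $a$ with delay $t_i$,
$$[X]_i\lesssim\mathsf Kr_i^{-1/2-\kappa},\qquad[A[a]]_i\lesssim\mathsf K^2r_i^{-1-2\kappa}|a| .\tag8$$
Each estimate below uses Lemma 4 a bounded number of times. We let $K$ be the maximum of the resulting variables.

## 5. Estimates on the nonlinearity

A *controlled sequence* is a triple $\mathbf u=(c,(u_k),(\tilde u_k))$, where $c\in\{0,1\}$ and $u_k,\tilde u_k$ are fields with delay $t_k$. We write
$$v_k=\sum_{l\le k}u_l,\quad \tilde v_k=\sum_{l\le k}\tilde u_l,\quad v=v_n,\quad\tilde v=\tilde v_n,\qquad e_k=u_k+cw_k+G^k*A[\tilde v_{j(k)}],$$
$$\mathcal L_i=A[v-v_{j(i)}]+B(cX+\tilde v).$$
Let $V$ and $m\ge1$ be weights, possibly random. We say that $\mathbf u$ has *size* $(V,m)$ if, everywhere and for all $k$,
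$$\|v_k\|,\|\tilde v_k\|\le V,\qquad\|u_k\|,\|\tilde u_k\|\le V(mr_k)^{1/4},\qquad\|e_k\|\le V(mr_k)^\gamma .$$

**Proposition 5.** Given controlled sequences $\mathbf u,\mathbf u'$, there is a tame $K$ for which the following holds almost surely. Suppose they have sizes $(V,m)$ and $(V',m)$. Put $\delta=\mathsf Km^{-1/4}$ and $\chi(y)=y^\gamma+y^3$. Then for all $i$,
$$r_i^2[\mathcal L_i]_i\lesssim\big((\delta^2+\delta^4)V+c\delta^5\big)\chi(mr_i),\tag9$$
$$r_i^2[\langle X,v,v'\rangle]_i\lesssim\big((\delta+\delta^3)VV'/m+\delta^4(cV'+c'V)\big)\chi(mr_i).\tag{10}$$

*Proof.* Write $\ell=r_i$, $J=j(i)$ and $j=j(k)$. For $l\ge j(k)$,
$$\|v_l-v_{j(k)}\|+\|\tilde v_l-\tilde v_{j(k)}\|\lesssim Vm^{1/4}r_k^{1/8}.\tag{11}$$
For $\gamma\le\alpha\le3$,
$$\mathsf K^qm^\beta\ell^\alpha\le\delta^q\,m^{q/4+\beta-\alpha}\,\chi(m\ell).\tag{12}$$

**The linear term.** Telescoping gives
$$\mathcal L_i=A_i[v_i-v_J]+\sum_{k\le i}B_k(cX+\tilde v)+\sum_{k>i}\Big((A_k-A_{k-1})[v_{k-1}-v_J]+A_k[u_k]+B_k(cX+\tilde v)\Big).\tag{13}$$
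By the definition of $e_k$,
$$A_k[u_k]+B_k(cX+\tilde v)=A_k[e_k]-cS_k^0-S^1_k[\tilde v_j]+\big(B_k\tilde v_j-\beta_k*\mathfrak B\tilde v_j\big)+B_k(\tilde v-\tilde v_j).$$

In the fourth term on the right, move the convolution onto the test kernel. For $\psi\in\Psi_i$, (3) and Cauchy–Schwarz give
$$\int\Big|\Big(\int\beta_k\Big)\psi-\psi*\beta_k\Big|\,\rho\lesssim|\sigma|^4\ell^2(r_k/\ell)^{1/2}.$$
So this term has $[\,\cdot\,]_i\lesssim\mathsf K^4V(r_k/\ell)^{1/2}$.

The other terms are bounded by (5), (6), (8) and (11). After summing over $k$, the contributions to $\ell^2[\mathcal L_i]_i$ are as follows.

| Terms | Bound |
|---|---|
| $A_i[v_i-v_J]$ and $(A_k-A_{k-1})[v_{k-1}-v_J]$ | $V\mathsf K^2m^{1/4}\ell^{9/8-2\kappa}$ |
| $A_k[e_k]$ | $V\mathsf K^2m^\gamma\ell^{1+\gamma-2\kappa}$ |
| $cS_k^0$, and $cB_kX$ for $k\le i$ | $c\,\mathsf K^5\ell^{3/2-2\kappa}$ |
| all remaining terms | $V\mathsf K^4m^{1/4}\ell^{2-\kappa}$ |

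The sum in the second row converges because $\gamma>1+2\kappa$. Now (12) gives (9).

**The bilinear term.** We have
$$\langle X,v,v'\rangle=\langle X_i,v_i,v_i'\rangle+\sum_{k>i}\Big(\langle Y_k,v_{k-1},v'_{k-1}\rangle+\langle X_k,u_k,v_k'\rangle+\langle X_k,u_k',v_{k-1}\rangle\Big).\tag{14}$$
The first term and the terms with $Y_k$ contribute $\lesssim VV'\mathsf K\ell^{3/2-\kappa}$ to the left side of (10). Next,
$$\langle X_k,u_k,v'_k\rangle=\langle X_k,u_k+cw_k,v_k'\rangle-c\langle X_k,w_k,v_k'-v_j'\rangle-cS^2_k[v_j'].$$
By (8), $\|u_k+cw_k\|\lesssim V\big((mr_k)^\gamma+\mathsf K^2r_k^{1-2\kappa}\big)$. So the first term on the right contributes
$$\lesssim VV'\big(\mathsf Km^\gamma\ell^{3/2+\gamma-\kappa}+\mathsf K^3\ell^{5/2-3\kappa}\big).$$
By (5), (6) and (11), the other two contribute $\lesssim cV'\mathsf K^4m^{1/4}\ell^{2-\kappa}$. The last term of (14) is treated in the same way. Now (12) gives (10). ∎

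**Remark 6.** The proof also bounds the tails of the series. For fixed $i$, the $k$-th summand over $k>i$ in (13) or (14) has $[\,\cdot\,]_i$ at most $C_ir_k^{1/25}$ times a fixed polynomial in $\mathsf K,m,V,V'$.

## 6. Proof of Theorem A

Let $\sigma>0$. Define $u_k$ by replacing $G$ with $G^k$ on the right of (4). Then $\mathbf u^*=(1,u,u)$ is a controlled sequence, and
$$v_k(t)=P_{t_k}v(t-t_k),\qquad e_k=-G^k*\big(\mathcal L_k+3\langle X,v,v\rangle+v^3\big).\tag{15}$$

We shall choose a large constant $\Lambda\ge1$ and then a small constant $\delta_0$, with $\eta:=\Lambda^2\delta_0\le1$. Constants $C$ in this section depend on neither. For $R_0>0$ put $R=R_0\rho^{4\kappa}$ and $m=1+R$. Let $\mathrm H(R_0)$ be the statement that, everywhere and for all $k$,
$$\|v\|\le R,\qquad\|u_k\|\le\Lambda R(mr_k)^{1/4},\qquad\|e_k\|\le\Lambda R(mr_k)^\gamma .$$
Almost surely $\mathrm H(R_0)$ holds for some finite $R_0$, because fields grow more slowly than $\rho^{4\kappa}$. Set
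$$R_*=\sigma K/\delta_0+(\sigma K/\delta_0)^4.$$

**Claim.** If $R_0\ge R_*$, then $\mathrm H(R_0)$ implies $\mathrm H(0.9R_0)$.

Assume $R_0\ge R_*$ and $\mathrm H(R_0)$. By (15), $\|v_k\|\le CR$. So $\mathbf u^*$ has size $(V,m)$ with $V=\Lambda R$, provided $\Lambda\ge C$. Also $\mathsf K\le\delta_0\min(R,R^{1/4})$, so $\delta\le\delta_0\min(1,R)$. Hence (5), (8) and Proposition 5 give
$$\begin{gathered}
\|w_k\|\le\eta Rr_k^{1/4},\qquad r_k^2[A[v_{j(k)}]]_k\lesssim\eta R(mr_k)^{1/2},\\
r_k^2[\mathcal L_k+3\langle X,v,v\rangle]_k\lesssim\eta R\,\chi(mr_k).
\end{gathered}\tag{16}$$

**The bounds on $u_k$ and $e_k$.** At points where $mr_k>1$, use $\|u_k\|\le CR$, the definition of $e_k$, and (16). At points where $mr_k\le1$, use (15), (16) and $\|G^k*v^3\|\lesssim r_k^2R^3$ to bound $e_k$, and then recover $u_k$ from $e_k$. In both cases
$$\|u_k\|\le CR(mr_k)^{1/4},\qquad\|e_k\|\le CR(mr_k)^\gamma.$$
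Fix $\Lambda\ge2C$. Then these two bounds in $\mathrm H(R_0)$ improve by a factor $1/2$.

**The bound on $v$.** Fix a point $z$. From now on $R$ and $m$ without an argument are evaluated at $z$. Let $\mu=3R^2$ and $G_\mu=e^{-\mu t}G$. Put $g=A[v]+B(X+v)+3\langle X,v,v\rangle$. The resolvent identity $G=G_\mu+\mu G_\mu*G$ turns (4) into
$$v=G_\mu*(\mu v-v^3)-G_\mu*W-G_\mu*g .$$

The matrix $v$ is Hermitian, and $|3R^2y-y^3|\le2R^3$ for real $|y|\le2R$. By the spectral theorem, $\|\mu v-v^3\|\le2R^3$ at every point $z'$ with $R(z')\le2R$. At the other points we have $\rho(z-z')>2^{25}$, and
$$\|\mu v-v^3\|(z')\le R(z')^3\le2^{-25}\rho(z-z')^2R^3.$$
The random walk has second moment $2dt$, so $\int G_\mu\rho^2\le24/(\mu+1)$. Also $\int G_\mu=1/(\mu+1)$. Therefore
$$\|G_\mu*(\mu v-v^3)(z)\|\le\frac{(2+24\cdot2^{-25})R^3}{3R^2+1}\le0.7R .$$

With $w=\sum_kw_k$ we have $G_\mu*W=w-\mu G_\mu*w$. By (16) its norm at $z$ is $\lesssim\eta R$.

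For the last term, suppose first that $m\varepsilon\le1$. The kernel $e^{-\mu(t-t_k)}G^k$ belongs to $\Psi_k$, and $e^{-\mu t_k}\lesssim e^{-(mr_k)^2/2}$ for all $k\le n$. Since $g=A[v_{j(k)}]+\mathcal L_k+3\langle X,v,v\rangle$ for each $k$, (16) gives
$$\|G_\mu*g(z)\|\lesssim\eta R\sum_ke^{-(mr_k)^2/2}\big((mr_k)^{1/2}+(mr_k)^3\big)\lesssim\eta R .$$

If instead $m\varepsilon>1$, use (5) with $k=n$. It gives, everywhere,
$$\|g\|\lesssim\mathsf K^2\varepsilon^{-1-2\kappa}V+\mathsf K\varepsilon^{-1/2-\kappa}V^2+\mathsf K^4\varepsilon^{-\kappa}\big(\mathsf K\varepsilon^{-1/2-\kappa}+V\big).$$
At $z$ the right side is $\lesssim\eta Rm^2$. Since $\int G_\mu\rho^2\lesssim m^{-2}$, we again get $\|G_\mu*g(z)\|\lesssim\eta R$.

Thus $\|v(z)\|\le(0.7+C\eta)R\le\frac34R$ for $\delta_0$ small. Replacing $R_0$ by $0.9R_0$ multiplies each right side in $\mathrm H(R_0)$ by at least $0.9^{1+\gamma}>\frac34$. This proves the claim.

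The variable $K$ does not depend on $R_0$. Iterating the claim therefore shows that
$$\mathrm H(R_*)\text{ holds almost surely.}\tag{17}$$
Take $\Phi^0=X(0,\cdot)/\sigma$. Then $\|\Phi(0,x)-\Phi^0(x)\|\lesssim(K+\sigma^3K^4)(1+|x|)^{4\kappa}$, and $K^4$ is tame. The bound on $\Phi(\varphi)$ follows by stationarity, because $\Phi^0(\varphi)$ is a GUE matrix of variance at most $\|\varphi\|_{L^2(\mathbb T)}^2$. ∎

## 7. Proof of Theorem B

Fix a sequence of parameters $\nu$ along which $N,L\to\infty$ and $\varepsilon\to0$. For random matrices or scalars $F=(F^\nu)$ define
$$|\!|\!|F|\!|\!|=\sup_{p<\infty}\ \limsup_\nu\|F^\nu\|_p .$$
By Hölder's inequality this seminorm is submultiplicative. Tame variables satisfy $|\!|\!|K|\!|\!|\le C$.

### Step 1: a contraction

For a controlled sequence, given for each $\nu$, put
$$U=\max_k\Big(r_k^{-1/4}\|u_k\|+\tfrac14r_k^{-1/4}\|\tilde u_k\|+r_k^{-\gamma}\|e_k\|\Big),\qquad\|\mathbf u\|_*=|\!|\!|\sup\nolimits_{[0,1]^{1+d}}U|\!|\!| .$$
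The function $V(z)=C\sup_{z'}U(z')/\rho(z-z')$ is a weight, and $\mathbf u$ has size $(V,1)$. For $p\ge6$, bound the $p$-th power of this supremum by a sum over unit cells and use stationarity. This gives $|\!|\!|\sup_{[0,1]^{1+d}}V|\!|\!|\lesssim\|\mathbf u\|_*$.

For complex $|\sigma|\le1$ define $\mathcal T(1,u,\tilde u)=(1,u^+,u)$, where
$$u_k^+=-G^k*\big(W+A[v]+3\langle X,v,v\rangle+v^3+B(X+\tilde v)\big).$$
The counterterm thus lags by one step. Equivalently,
$$u_k^+=-w_k-G^k*A[v_{j(k)}]+e_k^+,\qquad e_k^+=-G^k*\big(\mathcal L_k+3\langle X,v,v\rangle+v^3\big).\tag{18}$$

Apply (5), (8) and Proposition 5 with $m=1$. The supremum of $\delta$ over the unit cell has seminorm $\lesssim|\sigma|$. The difference of two controlled sequences with $c=1$ is a controlled sequence with $c=0$. So, if $\|\mathbf u\|_*,\|\mathbf u'\|_*\le\eta_1\le1$,
$$\|\mathcal T\mathbf u\|_*\le\tfrac14\eta_1+C(|\sigma|+\eta_1^3),\qquad\|\mathcal T\mathbf u-\mathcal T\mathbf u'\|_*\le\big(\tfrac14+C|\sigma|+C\eta_1^2\big)\|\mathbf u-\mathbf u'\|_* .$$
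The terms with $\frac14$ come from the third component of $\mathcal T\mathbf u$.

Choose $\eta_1$ and then $\sigma_0$ small. For $|\sigma|\le\sigma_0$, the map $\mathcal T$ preserves the ball of radius $\eta_1$ and contracts it by a factor $1/2$. Decreasing $\sigma_0$ if necessary, the ball contains $\mathbf u^{(0)}=(1,(-w_k),0)$.

For real $\sigma>0$, (17) gives $\|\mathbf u^*\|_*\lesssim\sigma$. So we may assume that the ball also contains the true solution $\mathbf u^*$, which is a fixed point of $\mathcal T$.

Put $\lambda_0=\sigma_0^2$ and $\mathbf u^{(q)}=\mathcal T^q\mathbf u^{(0)}$. Then
$$|\!|\!|v^{(q+1)}(0)-v^{(q)}(0)|\!|\!|\lesssim2^{-q}\quad(|\sigma|\le\sigma_0),\qquad|\!|\!|v(0)-v^{(q)}(0)|\!|\!|\lesssim2^{-q}\quad(0<\sigma\le\sigma_0).\tag{19}$$

### Step 2: strong convergence

We use the theorems of Voiculescu [19] and of Haagerup and Thorbjørnsen [20]. They state that the normalised trace and the operator norm of a polynomial in independent GUE matrices converge in probability to those of the same polynomial in free semicircular variables.

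For real $h_1,\dots,h_l\in C_c(\mathbb R^{1+d})$, restricted to the lattice, the covariances of the $\xi(h_i)$ converge. So, using the GUE moment bounds,
$$\operatorname{tr}\mathsf P(\xi(h))\to\tau(\mathsf P(s(h))),\qquad\|\mathsf P(\xi(h))\|\to\|\mathsf P(s(h))\|\qquad\text{in every }L^p.\tag{20}$$

For $\mathbf F\in\mathcal S$, write $F\Rightarrow\mathbf F$ if there are $\mathsf P$ and $h$ that make both $|\!|\!|F-\mathsf P(\xi(h))|\!|\!|$ and $\|\mathbf F-\mathsf P(s(h))\|$ arbitrarily small. By (20), this relation has the following properties.

- The limit is unique, and $\|\mathbf F\|=|\!|\!|F|\!|\!|$.
- We have $\operatorname{tr}F^\nu\to\tau(\mathbf F)$ and $\|F^\nu\|\to\|\mathbf F\|$ in every $L^p$.
- The relation is preserved by sums, products, adjoints, normalised traces, and limits in $|\!|\!|\cdot|\!|\!|$.

Call a field $F$ *convergent* if it is a translation-equivariant function of the noise and $F(0)\Rightarrow\mathbf F$ for some $\mathbf F$.

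Convolution preserves convergence whenever the kernels, extended as piecewise constant functions, converge in $L^1(\mathbb R^{1+d})$. Indeed, by stationarity and Minkowski's inequality we may replace $F$ by the translates of one polynomial $\mathsf P(\xi(h))$, and the kernel by a fixed function in $C_c$. The convolution is then approximated by Riemann sums, because $h$ is uniformly continuous. The same argument applies to $\int\varphi(x)F(0,x)\,dx$.

### Step 3: the iterates converge

Fix $k$. By the local limit theorem and the heat kernel bounds, $G^k$ converges in $L^1\cap L^2$ to its continuum analogue. The effect of periodisation vanishes as $L\to\infty$, and $\beta_k$ converges in $L^1$. So $X_k$ and $:\!X_k^3\!:$ are convergent, and $A_k[\cdot]$ and $B_k$ preserve convergence.

Next consider $w_k$. The difference $W-:\!X_l^3\!:$ is a sum of three Wick monomials, each with a leg $X-X_l$. The covariance of this leg is at most $|\sigma|^2\mathcal C\,1_{|t|\le t_l}$ in modulus. By Lemma 1, Hölder's inequality and Lemma 3(b) with $q=4$,
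$$|\!|\!|w_k(0)-G^k*:\!X_l^3\!:(0)|\!|\!|^2\le C_k\,r_l^{1/2}.$$
Hence $w_k$ is convergent. By (6), so is $G^k*X=G^k*X_k+\sum_{l>k}G^k*Y_l$.

Suppose that $\|\mathbf u\|_*<\infty$ and that all $u_k$ and $\tilde u_k$ are convergent. Then $v$ and $\tilde v$ are convergent, since their series have geometric tails.

Fix $i$. In formula (18) for $u_i^+$, insert the expansions (13), (14) and $A=A_i+\sum_{k>i}(A_k-A_{k-1})$. After convolution with $G^i$, each summand is convergent. By (6) and Remark 6, the tails tend to zero in $|\!|\!|\cdot|\!|\!|$. So $u_i^+$ is convergent.

By induction, $v^{(q)}(0)\Rightarrow\mathbf v^{(q)}$ for every $q$ and every $|\sigma|\le\sigma_0$.

### Step 4: the master field

By (19), $\mathbf v^{(q)}$ converges in norm to some $\mathbf v\in\mathcal S$, uniformly in $|\sigma|\le\sigma_0$. For real $\sigma>0$, (19) also gives $v(0)\Rightarrow\mathbf v$.

Let $\mathbf v(x)$ be the translate of $\mathbf v$ by $x$. Let $\boldsymbol\Phi_0(\varphi)$ be the limit of $\Phi^0(\varphi)$, which is the semicircular field with covariance $(1-\Delta)^{-1}$. Define
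$$\boldsymbol\Phi_\lambda(\varphi)=\boldsymbol\Phi_0(\varphi)+\sigma^{-1}\int\varphi(x)\,\mathbf v(x)\,dx .$$
This is a tempered distribution. By (19), stationarity and Step 2, $\Phi(\varphi)\Rightarrow\boldsymbol\Phi_\lambda(\varphi)$.

The element $\mathbf v$ is built from $s$ by products, traces, norm limits and convolutions with fixed $O(d)$-invariant continuum kernels. So it does not depend on the sequence $\nu$, and $\boldsymbol\Phi_\lambda$ is Euclidean covariant. This proves part 1.

Each $v^{(q)}$ is an odd polynomial in $\sigma$ whose degree is bounded independently of $\nu$. Hence so is $\mathbf v^{(q)}$. The uniform limit $\mathbf v$ is odd and holomorphic in $\sigma$, so $\boldsymbol\Phi_\lambda$ is holomorphic in $\lambda=\sigma^2$.

### Step 5: the planar series

Put $\Phi^{(q)}=(X+v^{(q)})/\sigma$. At fixed $\nu$, the moments of (1) stay bounded as $\lambda\downarrow0$. So $v=O(\sigma^3)$ in every $L^p$, and induction gives $v-v^{(q)}=O(\sigma^{2q+5})$.

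Let $s_{\nu,k}$ be the $k$-th coefficient of the perturbation series of $\mathbb E\operatorname{tr}\Phi(\varphi_1)\cdots\Phi(\varphi_l)$. For $q\ge k$ it equals the $k$-th coefficient of the polynomial $\mathbb E\operatorname{tr}\Phi^{(q)}(\varphi_1)\cdots\Phi^{(q)}(\varphi_l)$.

By Step 3 these polynomials converge along $\nu$, and their degrees are bounded, so their coefficients converge. Letting $q\to\infty$ shows that $\lim_\nu s_{\nu,k}$ is the $k$-th Taylor coefficient of $\tau(\boldsymbol\Phi_\lambda(\varphi_1)\cdots\boldsymbol\Phi_\lambda(\varphi_l))$.

By the genus expansion, $s_{\nu,k}$ is a polynomial in $N^{-2}$ whose constant term is the sum of the renormalised planar lattice diagrams of order $k$. The limit does not depend on the sequence $\nu$, so we may let $N$ grow fast enough that the other terms vanish. This proves part 2.

At first order, Wick ordering leaves no correction to the two-point function. The four-point function receives the four planar attachments of one vertex of weight $-\lambda/4$. Odd moments vanish by symmetry. Hence the fourth free cumulant is
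$$\tau(\boldsymbol\Phi_\lambda(\varphi)^4)-2\tau(\boldsymbol\Phi_\lambda(\varphi)^2)^2=-\lambda\int\big((1-\Delta)^{-1}\varphi\big)^4dx+O(\lambda^2).$$
This proves part 3. ∎
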